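\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\en}{\mathsf{e}}
\newcommand{\jv}[1]{\langle #1\rangle}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Well-posedness by noise for the Boltzmann equation]{Well-posedness by noise for the Boltzmann equation in two space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Boltzmann equation with angular cutoff in two space dimensions, for elastic and for inelastic collisions. Global well-posedness of the deterministic equation for large data is an open problem. We show that global existence, uniqueness and stability hold once an arbitrarily weak, velocity dependent transport noise is added.
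\end{abstract}
\maketitle

\section{Introduction}

This paper establishes global well-posedness, for large data, of the stochastic Boltzmann equation
\begin{align}
& df+\bar v\cdot\nabla f\,dt+\nabla f\circ dW_t(v)=Q(f,f)\,dt\quad\text{on }[0,T]\times\X\times\R^n,\label{eq:main}\\
& f(0,\cdot)=f_0.\nonumber
\end{align}
The position $x$ lies in $\X=\mathbb T^2$ or $\X=\R^2$, the velocity $v$ lies in $\R^n$ with $n\ge2$, and $\bar v=(v_1,v_2)$. The case $n=2$ is a planar gas, and $n=3$ is a three-dimensional gas whose state does not depend on $x_3$. The model noise is the continuous centered Gaussian field with two independent components, each of covariance
\begin{equation}\label{eq:levy}
\E\big[W^i_t(v)W^i_s(v_*)\big]=\frac{\nu}{2}\,(t\wedge s)\big(|v|+|v_*|-|v-v_*|\big).
\end{equation}
It is a Brownian motion in time and a L\'evy Brownian field in velocity. For hard spheres our main result (Theorem \ref{thm:main} below) takes the following form.

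\begin{thm*}
Let $Q$ be the hard sphere collision operator with restitution coefficient in $[0,1]$, and let $\nu>0$. If $f_0\ge0$ and
\[
\int_{\X\times\R^n}f_0\,\big(1+|v|^4+\log^2(1+f_0)\big)\,dxdv<\infty,
\]
then \eqref{eq:main} has a unique solution on every interval $[0,T]$. Almost surely, the same integral for $f_t$ stays bounded on $[0,T]$.
\end{thm*}

Without noise, the large data Cauchy problem is one of the central open questions of kinetic theory, see Villani \cite{V02}. For elastic collisions, DiPerna, Lions \cite{DL89} constructed global renormalized solutions. The collision term of these solutions is not known to be integrable, and the general uniqueness theory requires that a strong solution exists (Lions \cite{L94}). In three space dimensions a recent preprint \cite{O26} constructs two distinct entropy solutions with the same initial datum. Unique global solutions are available near equilibrium (Ukai \cite{U74}, and Duan, Huang, Wang, Yang \cite{DHWY17} for large amplitudes with small relative entropy), near vacuum (Illner, Shinbrot \cite{IS84}) and near spatially homogeneous states (Arkeryd, Esposito, Pulvirenti \cite{AEP87}). More can be said in one space dimension, see Arkeryd \cite{A88}, Cercignani \cite{C05} and Biryuk, Craig, Panferov \cite{BCP06}. For inelastic collisions there is no $H$-theorem, and even the existence of global solutions for large data is open in dimension two and higher. We refer to Villani \cite{V06} for this problem, to Benedetto, Pulvirenti \cite{BP01} for a one-dimensional model and to Alonso \cite{A09} for data near vacuum.

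It is natural to ask whether a conservative noise can make the Boltzmann equation well posed. The closest earlier work known to us is that of Punshon-Smith, Smith \cite{PS18}. They add a random force to the elastic equation and obtain renormalized martingale solutions, without uniqueness. The theorem above answers the question positively in two space dimensions. To our knowledge, it is the first global well-posedness result for general large data for a Boltzmann equation with local collisions and conservative transport in more than one space dimension.

The noise in \eqref{eq:main} translates all particles of velocity $v$ by the same random vector. It does not smooth $f$ in $x$, and it preserves mass, momentum, energy and entropy. For \eqref{eq:levy}, the law of the relative displacements is invariant under Galilean transformations. The dependence on $v$ is indispensable, since a noise $W_t$ common to all velocities is removed by the change of variables $x\mapsto x+W_t$. What helps is that two particles which are able to collide also diffuse relative to each other.

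Well-posedness by transport noise goes back to Flandoli, Gubinelli, Priola \cite{FGP10} for linear equations. Eulerian proofs were given by Attanasio, Flandoli \cite{AF11} and Beck, Flandoli, Gubinelli, Maurelli \cite{BFGM19}. Scalar conservation laws with irregular flux were treated by Gess, Maurelli \cite{GM18} and Gess, Smith \cite{GS19}. Transport noise that depends on the kinetic variable appears in Lions, Perthame, Souganidis \cite{LPS13} and Gess, Souganidis \cite{GS17}. In another direction, Flandoli, Luo \cite{FL21} and Agresti \cite{Ag24} showed that a strong noise on small spatial scales delays blow-up with high probability. Here the noise is constant in space and arbitrarily weak, and the conclusion holds with probability one.

We now describe the proof, whose starting point is the method of \cite{GM18}. There, one takes the expectation of a quadratic function of a kinetic density, so that the noise produces a Laplacian. An uncontrolled term is then removed by integrating in the kinetic variable. The resulting parabolic inequality is not closed. It is exploited through a single test function, which is a supersolution for all values of the kinetic variable at once.

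We apply this scheme to pairs of particles. For the noise \eqref{eq:levy}, the function $\Pi(t,z,v,v_*)=\E\int f_t(y+z,v)f_t(y,v_*)\,dy$ formally solves
\[
\partial_t\Pi+(\bar v-\bar v_*)\cdot\nabla_z\Pi=\frac\nu2|v-v_*|\,\Delta_z\Pi+\text{collision terms}.
\]
The collision terms are cubic in $f$, but they vanish against test functions independent of $v$ and $v_*$. We therefore construct one function $G(z)\ge0$, with a logarithmic singularity at the origin, such that for all $v,v_*$
\[
\frac\nu2|v-v_*|\,\Delta G+(\bar v-\bar v_*)\cdot\nabla G\le|v-v_*|\,(-c\,\delta_0+C).
\]
Testing with $G$ bounds $\E\int|v-v_*|f(x,v)f(x,v_*)$, which is the collision rate. The same argument bounds the rate of encounters between any two transported densities (Lemma \ref{lem:key}). We use it to propagate the fourth moment, then $f\log(1+f)$, and then $f\log^2(1+f)$. In two dimensions the last bound makes the logarithmic potential of $f$ small on small scales. This smallness closes an $L^1$ stability estimate, which gives both existence and uniqueness. The $H$-theorem is never used.

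Several other ingredients are borrowed. The quadratic functional is a parabolic relative of the one-dimensional functional of Bony \cite{B87}, which Ha, Tzavaras \cite{HT03} used for $L^1$ stability. For systems with true diffusion, bounds of this kind correspond to the duality estimate of Pierre, Schmitt \cite{PS00} and to the moment bounds of Hammond, Rezakhanlou \cite{HR07}. The pointwise estimates on $Q$ adapt arguments from \cite{ADVW00,DM05,L94,MW99}.

\begin{rem}
We prove nothing about the deterministic equation, and our constants blow up as $\nu\to0$. Data depending on three space variables are not covered either. In that case $G$ has a Coulomb singularity, and our bounds on $f$ do not control the corresponding potential.
\end{rem}

\subsection{Notation}
We work on a probability space $(\Omega,\mathcal A,P)$ with a complete right-continuous filtration $(\mathcal F_t)$, and we fix $T>0$. We set $\jv v=(1+|v|^2)^{1/2}$ and $\en=\en(v)=\jv v^2$. The space $L^1_k$ has the norm $\|f\|_k=\int\jv v^k|f|\,dxdv$, and $L^1=L^1_0$. For a function $\phi$ of $v$ we write $\phi_*$, $\phi'$, $\phi'_*$ for its values at $v_*$, $v'$, $v'_*$. We let $\sgn(s)=1$ for $s>0$ and $\sgn(s)=-1$ for $s\le0$. For $k=1,2$ we put
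\[
\psi_k(s)=\int_0^s\log^k(1+u)\,du,\qquad\text{so that}\qquad\psi_k(s)\le s\log^k(1+s)\le2^{k+1}\psi_k(s).
\]
With the exponent $\gamma\in(0,1]$ of the collision kernel, let $\Gamma(w)=\max(|w|^\gamma,|w|)$. Note that $\Gamma(v-v_*)\le\jv v\jv{v_*}$. For nonnegative $f,p,q$ and $0<r\le1/4$ we define
\begin{gather*}
\cE(f)=\|f\|_4+\int\psi_2(f)\,dxdv,\qquad
U_r(q)=\sup_{x\in\X}\int\log_+\frac{r}{|x-y|}\;q(y,v)\,dydv,\\
\cR(p,q)=\int\Gamma(v-v_*)\,p\,q_*\,dvdv_*,\qquad R(p,q)=\int_\X\cR\big(p(x,\cdot),q(x,\cdot)\big)\,dx,
\end{gather*}
and $U=U_{1/4}$. By Fatou's lemma, $\cE$, $U_r$ and $R$ are lower semicontinuous with respect to convergence in $L^1$. Constants $C$ depend only on the parameters in assumptions (B) and (W) below. Any further dependence is shown by subscripts.

\subsection{Organization of the paper}
Section \ref{sec:def} contains the assumptions, the notion of solution and the approximating equations. The main theorem is stated and proved in Section \ref{sec:wp}. The test function and the bounds on $U_r$ are the subject of Appendix \ref{app:G}. Appendix \ref{app:Q} collects the estimates on the collision operator.

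\section{Definitions and the truncated equation}\label{sec:def}

Let $\alpha\in[0,1]$ be the restitution coefficient, $\alpha=1$ being the elastic case. For $v,v_*\in\R^n$ and $\sigma\in S^{n-1}$, put $w=v-v_*$ and
\[
w'=\frac{1-\alpha}2\,w+\frac{1+\alpha}2\,|w|\sigma,\qquad v'=\frac{v+v_*+w'}2,\qquad v'_*=\frac{v+v_*-w'}2.
\]
Then $v'+v'_*=v+v_*$ and $\en'+\en'_*\le\en+\en_*$, with equality if $\alpha=1$. We make two assumptions.
\begin{itemize}
\item[(B)] The collision kernel is $B=|w|^\gamma\,b(\sigma\cdot w/|w|)$, where $0<\gamma\le1$, $b\ge0$ and $\beta:=\int_{S^{n-1}}b(\sigma_1)\,d\sigma<\infty$.
\item[(W)] The $\R^2$-valued field $W_t(v)$ is adapted and continuous in $(t,v)$, with $W_0=0$. For all $v,v_*$, the process $W(v)-W(v_*)$ is an $(\mathcal F_t)$-Brownian motion with covariance matrix $a(v,v_*)\,t\,\mathrm{Id}$. For some $\nu,\bar\nu>0$,
\[
\nu\,\Gamma(v-v_*)\le a(v,v_*)\le\bar\nu\,\jv v\jv{v_*}.
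\]
\end{itemize}
Hard spheres satisfy (B) with $\gamma=1$. The field \eqref{eq:levy} has $a=\nu|v-v_*|$ and satisfies (W) with $\gamma=1$. For $\gamma<1$ one adds an independent field with $|\cdot|^\gamma$ in place of $|\cdot|$ in \eqref{eq:levy}.

The collision operator $Q=Q^+-Q^-$ acts in $v$ only and is defined by
\[
\int Q^+(f,f)\,\phi\,dv=\int Bff_*\,\phi'\,d\sigma dvdv_*,\qquad Q^-(f,f)=\beta f\int|w|^\gamma f_*\,dv_*.
\]
The symmetry $(v,v_*,\sigma)\mapsto(v_*,v,-\sigma)$ gives
\begin{equation}\label{eq:weak}
\int Q(f,f)\,\phi\,dv=\int Bff_*(\phi'-\phi)=\frac12\int Bff_*(\phi'+\phi'_*-\phi-\phi_*).
\end{equation}
If $\alpha=1$, the map $\sigma\mapsto-\sigma$ exchanges $v'$ and $v'_*$. In that case we replace $b(s)$ by $(b(s)+b(-s))1_{s>0}$, which does not change $Q^\pm$. Lemma \ref{lem:change} shows that $Q^+(f,f)$ is a function. If $\en\,Q^-(f,f)$ is integrable, then so is $\en\,Q^+(f,f)$, and
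\begin{equation}\label{eq:inv}
\int Q(f,f)\,dv=0,\qquad\int v\,Q(f,f)\,dv=0,\qquad\int\en\,Q(f,f)\,dv\le0,
\end{equation}
with equality if $\alpha=1$.

\subsection{Stochastic characteristics}
The characteristics of \eqref{eq:main} are the translations by $X_t(v)=t\bar v+W_t(v)$. We write
\[
p^\#_t(x,v)=p_t(x+X_t(v),v).
\]
The maps $p\mapsto p^\#$ are isometries of each $L^1_k$, strongly continuous in $t$.

\begin{defn}
An adapted process $p$ with continuous paths in $L^1$ and deterministic $p_0$ is \emph{transported} if there is a progressively measurable $L^1$-valued process $\D p$ such that, almost surely, $\int_0^T\|\D p\|_0\,dt<\infty$ and
\begin{equation}\label{eq:transp}
p^\#_t=p_0+\int_0^t(\D p)^\#_s\,ds\qquad\text{for all }t\in[0,T].
\end{equation}
\end{defn}

We choose a jointly measurable progressive representative of $\D p$, and we define $p^\#$ pointwise by \eqref{eq:transp}. For a.e.\ $(x,v)$, the process $p^\#(x,v)$ is then adapted and absolutely continuous in time. So the ordinary chain rule applies. The process $|p|$ is transported with $\D|p|=\sgn(p)\D p$. If $p\ge0$ is bounded, then $\psi_k(p)$ is transported with $\D\psi_k(p)=\log^k(1+p)\D p$. If $p_0\in L^1_k$ and $\int_0^T\|\D p\|_k\,dt<\infty$, then $\jv v^kp$ is transported. Moreover, $\frac d{dt}\int p\,dxdv=\int\D p\,dxdv$.

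\begin{defn}\label{def:sol}
A \emph{solution} to \eqref{eq:main} is a transported process $f\ge0$ with $f_0\in L^1_2$ such that, almost surely, $\int_0^T\|Q^-(f,f)\|_2\,dt<\infty$ and $\D f=Q(f,f)$.
\end{defn}

This is the mild form of the Stratonovich equation \eqref{eq:main}, compare the flow transformation in \cite[Section 2.1]{GM18}. No renormalization is involved. By \eqref{eq:inv}, every solution conserves mass and momentum. Its energy is nonincreasing, and constant if $\alpha=1$. To treat solutions and their approximations together we use a wider class.

\begin{defn}
An \emph{approximate solution} is a transported process $f\ge0$ with $f_0\in L^1_2$ such that, almost surely, $\int_0^T(\|Q^-(f,f)\|_2+\|\D f\|_2)\,dt<\infty$ and
\[
\int\D f\,dv=0,\qquad\int\en\,\D f\,dv\le0\qquad\text{for a.e. }(t,x).
\]
Its \emph{residual} is $\cN(f)=\D f-Q(f,f)$.
\end{defn}

Every approximate solution satisfies $\|f_t\|_2\le\|f_0\|_2$.

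\subsection{The case of truncated collisions}
For integers $m\ge2$ let
\[
T_mf=\min(f_+,m)\,1_{|v|\le m},\qquad Q_m(f)=Q(T_mf,T_mf).
\]

\begin{prop}\label{prop:trunc}
The map $Q_m$ is globally Lipschitz from $L^1$ to $L^1_2$. For every $f_0\ge0$ in $L^1$ there is a transported process $f^m$ with
\[
\D f^m=Q_m(f^m),\qquad f^m_0=T_mf_0.
\]
It is adapted to the filtration of $W$, it satisfies $0\le f^m\le C_{m,T}1_{|v|\le2m}$, and it is an approximate solution.
\end{prop}

\begin{proof}
The function $T_mf$ is bounded by $m$ and supported in $|v|\le m$, and $T_m$ is a contraction in $L^1$. Hence $Q_m$ is Lipschitz on $L^1$. Since $|v'|^2\le|v|^2+|v_*|^2$, the function $Q_m(f)$ is supported in $|v|\le2m$. For $\phi\ge0$, Lemma \ref{lem:change} gives $\int Q^+(T_mf,T_mf)\,\phi\,dv\le C_m\int\phi\,dv$. Therefore $|Q_m(f)|\le C_m1_{|v|\le2m}$.

For each $\omega$, \eqref{eq:transp} is now an ordinary differential equation in $L^1$ for $(f^m)^\#$, with a globally Lipschitz right hand side. Picard iteration gives a solution that is adapted to $W$, and the upper bound follows. Where $f^m<0$ we have $T_mf^m=0$, so that $Q_m(f^m)\ge0$. Thus $(f^m)^\#$ cannot become negative. The last claim follows from \eqref{eq:inv}.
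\end{proof}

\section{Well-posedness for large data}\label{sec:wp}

The full statement of our result is as follows.

\begin{thm}\label{thm:main}
Assume \textup{(B)} and \textup{(W)}. Let $f_0\ge0$ with $1+\cE(f_0)\le M<\infty$. Then \eqref{eq:main} has a solution $f$, and every solution with initial datum $f_0$ is indistinguishable from $f$. This solution is adapted to the completed filtration of $W$, and for all $\lambda\ge1$
\begin{equation}\label{eq:bounds}
\E\int_0^TR(\en f,\en f)\,dt\le C_{M,T},\qquad P\Big(\sup_{t\le T}\cE(f_t)>\lambda\Big)\le C_{M,T}\,\lambda^{-1/3}.
\end{equation}
Moreover, let $\lambda\ge M$ and $\tau_\lambda=T\wedge\inf\{t:\cE(f_t)>\lambda\}$. Then every solution $g$, with any initial datum $g_0\in L^1_2$, satisfies
\begin{equation}\label{eq:stabmain}
\E\sup_{t\le\tau_\lambda}\|f_t-g_t\|_2\le C_{\lambda,T}\,\|f_0-g_0\|_2.
\end{equation}
\end{thm}

\begin{rem}
Uniqueness holds in the whole class of Definition \ref{def:sol}, since no bound on $\cE(g)$ is required. As $T$ is arbitrary, the solution is global. By \eqref{eq:bounds} and \eqref{eq:stabmain}, it depends continuously on $f_0$, in probability in $C([0,T];L^1_2)$. The time $\tau_\lambda$ is a stopping time because the set $\{\cE>\lambda\}$ is open.
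\end{rem}

The theorem rests on an a priori bound and a stability estimate. For a path $f\ge0$ in $L^1$, put
\[
\Xi(f)=\sup_{t\le T}\cE(f_t)+\int_0^TR\big(\psi_1(f)+\en f,\en f\big)\,dt.
\]

\begin{prop}\label{prop:apriori}
Let $1+\cE(f_0)\le M$. The processes $f^m$ satisfy \eqref{eq:bounds} with constants independent of $m$. The random variables $\Xi(f^m)$ are bounded in probability.
\end{prop}

\begin{prop}\label{prop:stab}
Let $f,g$ be approximate solutions, $\lambda\ge1$, and let $\tau\le T$ be a stopping time. Assume that $\cE(f_0)\le\lambda$ and that $\cE(f_t)\le\lambda$ for $t<\tau$. Then
\[
\E\sup_{t\le\tau}\|f_t-g_t\|_2\le C_{\lambda,T}\Big(\|f_0-g_0\|_2+\E\int_0^\tau\|\cN(f)-\cN(g)\|_2\,dt\Big).
\]
\end{prop}

We first show how these two results imply the theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1: Convergence of $f^m$.} By Lemma \ref{lem:error} there are numbers $\epsilon_j\to0$ such that, for every path $u\ge0$ with $\Xi(u)<\infty$,
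\begin{equation}\label{eq:err}
\int_0^T\|Q(u,u)-Q_j(u)\|_2\,dt\le\epsilon_j\,\Xi(u).
\end{equation}
With Proposition \ref{prop:apriori} this shows that $\int_0^T\|\cN(f^m)\|_2\,dt\to0$ in probability. Fix $\lambda\ge M$ and $\delta,\eta>0$. Let $\tau$ be the minimum of $T$, of $\inf\{t:\cE(f^m_t)>\lambda\}$, and of the first time at which $\int_0^t\|\cN(f^m)-\cN(f^k)\|_2\,ds$ reaches $\delta$. Since $T_mf_0\to f_0$ in $L^1_2$, Propositions \ref{prop:apriori} and \ref{prop:stab} give
\[
\limsup_{m,k\to\infty}P\Big(\sup_{t\le T}\|f^m_t-f^k_t\|_2>\eta\Big)\le C_{M,T}\,\lambda^{-1/3}+C_{\lambda,T}\,\frac\delta\eta.
\]
We let $\delta\to0$ and then $\lambda\to\infty$. It follows that $f^m$ converges in probability in $C([0,T];L^1_2)$. The limit $f$ is nonnegative and adapted to the completed filtration of $W$.

\emph{Step 2: The limit is a solution.} Along a subsequence the convergence is almost sure. By lower semicontinuity and Fatou's lemma, $f$ satisfies \eqref{eq:bounds} and $\Xi(f)<\infty$ almost surely. In particular $\int_0^T\|Q^-(f,f)\|_2\,dt\le\beta\,\Xi(f)<\infty$. For every $j$, \eqref{eq:err} yields
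\[
\int_0^T\|Q_m(f^m)-Q(f,f)\|_2\,dt\le(\epsilon_m+\epsilon_j)\,\Xi(f^m)+\epsilon_j\,\Xi(f)+\int_0^T\|Q_j(f^m)-Q_j(f)\|_2\,dt.
\]
The map $Q_j$ is Lipschitz. Letting $m\to\infty$ and then $j\to\infty$, we see that the left hand side tends to zero in probability. Hence we can pass to the limit in \eqref{eq:transp}, and $\D f=Q(f,f)$.

\emph{Step 3: Stability and uniqueness.} Solutions are approximate solutions with zero residual, so \eqref{eq:stabmain} is a case of Proposition \ref{prop:stab}. If $g_0=f_0$, then $g=f$ on $[0,\tau_\lambda]$ for each $\lambda$. By \eqref{eq:bounds}, almost surely $\tau_\lambda=T$ for large $\lambda$.
\end{proof}

Both propositions follow from the next lemma, which is the only place where the law of the noise enters. For a transported process $p$ we denote its net local production by
\[
\Sigma(p)=\int_\X\Big(\int\D p\,dv\Big)_+dx.
\]

\begin{lem}\label{lem:key}
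There is a constant $C_0$ with the following property. Let $p,q\ge0$ be transported processes with $\int\D q\,dv\le0$ a.e. Then, for every $r\in(0,1/4]$ and every stopping time $\tau\le T$,
\[
\E\int_0^\tau R(p,q)\,dt\le C_0\,U_r(q_0)\|p_0\|_0+C_0\,\E\int_0^\tau\Big(U_r(q)\,\Sigma(p)+r^{-2}\|p\|_1\|q\|_1\Big)dt.
\]
\end{lem}

\begin{proof}
Let $G$ and $G^\varepsilon=G*\eta_\varepsilon$ be the functions of Lemma \ref{lem:G}. Let $\tau_N$ be the minimum of $\tau$ and of the first time at which $\int_0^t(\|\D p\|_0+\|\D q\|_0)\,ds$ reaches $N$.

\emph{Step 1: One pair of characteristics.} Put
\[
\hat p=p_0+\int_0^{\tau_N}|(\D p)^\#|\,dt,\qquad\hat q=q_0+\int_0^{\tau_N}|(\D q)^\#|\,dt.
\]
These functions dominate $p^\#$ and $q^\#$ on $[0,\tau_N]$, and
\begin{equation}\label{eq:dom}
\E\int\hat p(x,v)\,\hat q(y,v_*)\,dxdv\,dydv_*\le(\|p_0\|_0+N)(\|q_0\|_0+N).
\end{equation}
So $\E[\hat p(x,v)\hat q(y,v_*)]<\infty$ for a.e.\ $(x,v,y,v_*)$. We fix such a point, evaluate $p^\#$ at $(x,v)$ and $q^\#$ at $(y,v_*)$, and set
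\[
Z_t=x-y+X_t(v)-X_t(v_*),\qquad Y_t=G^\varepsilon(Z_t)\,p^\#_t\,q^\#_t\ge0.
\]
By (W) and It\^o's formula,
\begin{align*}
dY={}&\Big(\frac{a(v,v_*)}2\Delta G^\varepsilon+(\bar v-\bar v_*)\cdot\nabla G^\varepsilon\Big)(Z)\,p^\#q^\#\,dt\\
&+G^\varepsilon(Z)\big((\D p)^\#q^\#+p^\#(\D q)^\#\big)\,dt+p^\#q^\#\,\nabla G^\varepsilon(Z)\cdot d\big(W(v)-W(v_*)\big).
\end{align*}
Up to time $\tau_N$, the square root of the quadratic variation of the last term is at most a constant times $\hat p\hat q$. By the Burkholder--Davis--Gundy inequality, the stopped stochastic integral has mean zero. We use $Y_{\tau_N}\ge0$ and \eqref{eq:super} to obtain
\begin{align}
\pi\nu\,\E\int_0^{\tau_N}\Gamma(v-v_*)\,\eta_\varepsilon(Z)\,p^\#q^\#\,dt
\le{}&Y_0+Cr^{-2}\,\E\int_0^{\tau_N}\jv v\jv{v_*}\,p^\#q^\#\,dt\nonumber\\
&+\E\int_0^{\tau_N}G^\varepsilon(Z)\big((\D p)^\#q^\#+p^\#(\D q)^\#\big)\,dt.\label{eq:pair}
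\end{align}

\emph{Step 2: Integration over all pairs.} We integrate \eqref{eq:pair} in $(x,v,y,v_*)$. The last term is absolutely integrable by \eqref{eq:dom}, and the others are nonnegative, so we may exchange the integrals. For fixed $(t,\omega,v,v_*)$ we substitute $x+X_t(v)$ for $x$ and $y+X_t(v_*)$ for $y$. This removes the symbols $\#$ and turns $Z$ into $x-y$.

Write $\rho_p=\int p\,dv$ and $\rho_q=\int q\,dv$. Since $G^\varepsilon$ does not depend on the velocities, the last integrand in \eqref{eq:pair} becomes
\[
\int(G^\varepsilon*\rho_q)\Big(\int\D p\,dv\Big)dx+\int(G^\varepsilon*\rho_p)\Big(\int\D q\,dv_*\Big)dy.
\]
The second summand is nonpositive. By Lemma \ref{lem:G} we have $0\le G^\varepsilon*\rho_q\le C\,U_r(q)$, so the first one is at most $C\,U_r(q)\Sigma(p)$. For the same reason, the integral of $Y_0$ is at most $C\,U_r(q_0)\|p_0\|_0$. Thus
\[
\E\int_0^{\tau_N}R(p,\eta_\varepsilon*_xq)\,dt
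\]
is bounded by the right hand side of the asserted inequality, with $C_0$ independent of $r$, $\varepsilon$ and $N$. As $\varepsilon\to0$ we have $\eta_\varepsilon*_xq\to q$ a.e. Fatou's lemma and the limit $N\to\infty$ finish the proof.
\end{proof}

We turn to the a priori bound.

\begin{proof}[Proof of Proposition \ref{prop:apriori}]
We write $f$ for $f^m$, so that $\D f=Q(g,g)$ with $0\le g=T_mf\le f$. By Proposition \ref{prop:trunc}, all quantities below are bounded by deterministic constants depending on $m$. This justifies the uses of Gronwall's lemma. We have $\|f_t\|_2\le M$. Lemma \ref{lem:key} is applied with $r=1/4$ throughout. Put
\[
A_t=\int_0^tR(\en f,\en f)\,ds,\qquad A'_t=\int_0^tR(\psi_1(f),f)\,ds.
\]
Lemma \ref{lem:moments} and the chain rule give
\begin{equation}\label{eq:growth}
\|f_t\|_4+\int\psi_1(f_t)\le C(M+A_t),\qquad\int\psi_2(f_t)\le M+CA'_t,
\end{equation}
as well as
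\begin{equation}\label{eq:prod}
\int_0^t\Sigma(\psi_1(f))\,ds\le C\int_0^tR(f,f)\,ds\le CA_t.
\end{equation}

\emph{Step 1: The fourth moment.} Take $p=q=\en f$. Then $\Sigma(p)=0$, and $U(q_0)\le CM$ by Lemma \ref{lem:pot}. Furthermore, $\|p\|_1\|q\|_1=\|f\|_3^2\le\|f\|_2\|f\|_4$. Lemma \ref{lem:key} and \eqref{eq:growth} yield
\[
\E A_t\le CM^2+CM\int_0^t(M+\E A_s)\,ds.
\]
Hence $\E A_T\le C_{M,T}$, which is the first bound in \eqref{eq:bounds}.

\emph{Step 2: The bound on $\psi_2(f)$.} Let $N\ge1$ and $\tau=T\wedge\inf\{t:A_t\ge N\}$. By Lemma \ref{lem:pot} and \eqref{eq:growth}, $U(f_t)\le C(M+N)$ for $t\le\tau$. Take $p=\psi_1(f)$ and $q=f$. Since $\jv v\log(1+f)\le\en+\log^2(1+f)$, we have
\begin{equation}\label{eq:psi1}
\|\psi_1(f)\|_1\le\|f\|_2+8\int\psi_2(f).
\end{equation}
We apply Lemma \ref{lem:key} up to time $t\wedge\tau$ and use \eqref{eq:growth}, \eqref{eq:prod} and \eqref{eq:psi1}:
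\[
\E A'_{t\wedge\tau}\le CM^2+C(M+N)N+CM\int_0^t(M+\E A'_{s\wedge\tau})\,ds.
\]
So $\E A'_\tau\le C_{M,T}N^2$. By \eqref{eq:growth}, also $\E\sup_{t\le\tau}\cE(f_t)\le C_{M,T}N^2$. With Step 1 we get
\[
P\Big(\sup_{t\le T}\cE(f_t)>\lambda\Big)\le P(A_T\ge N)+C_{M,T}\frac{N^2}\lambda\le C_{M,T}\Big(\frac1N+\frac{N^2}\lambda\Big).
\]
The choice $N=\lambda^{1/3}$ gives the second bound in \eqref{eq:bounds}.

\emph{Step 3: The remaining part of $\Xi$.} Let $\lambda\ge M$ and let now $\tau=T\wedge\inf\{t:A_t+\cE(f_t)>\lambda\}$. By the previous steps, $P(\tau<T)\le C_{M,T}\lambda^{-1/3}$. Take $p=\psi_1(f)$ and $q=\en f$. For $t<\tau$, Lemma \ref{lem:pot} gives $U(q)\le C\lambda$, and \eqref{eq:psi1} gives $\|p\|_1\|q\|_1\le C\lambda^2$. By Lemma \ref{lem:key} and \eqref{eq:prod},
\[
\E\int_0^\tau R(\psi_1(f),\en f)\,dt\le C_T\,\lambda^2.
\]
Therefore $\int_0^TR(\psi_1(f),\en f)\,dt$ is bounded in probability, uniformly in $m$. So is $\Xi(f)$.
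\end{proof}

It remains to prove the stability estimate.

\begin{proof}[Proof of Proposition \ref{prop:stab}]
Let $h=f-g$ and $\cN=\cN(f)-\cN(g)$, and put
\[
\delta=\|h_0\|_2+\E\int_0^\tau\|\cN\|_2\,dt,\qquad y(t)=\E\sup_{s\le t\wedge\tau}\|h_s\|_2.
\]
We may assume $\delta<\infty$. Note that $y\le\|f_0\|_2+\|g_0\|_2$. Lemma \ref{lem:diff} with $\phi=1$ and with $\phi=\en$ gives
\begin{gather}
\Sigma(|h|)\le2\beta\,R(|h|,f)+\|\cN\|_0,\label{eq:h0}\\
\|h_t\|_2\le\|h_0\|_2+\int_0^t\big(2\beta\,R(|h|,\en f)+\|\cN\|_2\big)\,ds.\label{eq:h2}
\end{gather}

\emph{Step 1: Absorption on small scales.} Lemma \ref{lem:key} with $p=f+g$ and $q=f$, for which $\Sigma(p)=0$, shows that
\[
\E\int_0^\tau R(|h|,f)\,dt\le\E\int_0^\tau R(f+g,f)\,dt<\infty.
\]
By Lemma \ref{lem:pot} we can choose $r$, depending only on $\lambda$, such that $2\beta C_0U_r(f_t)\le1/2$ for $t=0$ and for $t<\tau$. We apply Lemma \ref{lem:key} with this $r$, with $p=|h|$ and $q=f$. Using \eqref{eq:h0} and $\|h\|_1\|f\|_1\le\lambda\|h\|_2$, we find
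\[
\E\int_0^{t\wedge\tau}R(|h|,f)\,ds\le\frac12\,\E\int_0^{t\wedge\tau}R(|h|,f)\,ds+C_\lambda\Big(\delta+\int_0^ty\,ds\Big).
\]
The first term on the right is finite and can be absorbed. By \eqref{eq:h0} again,
\begin{equation}\label{eq:sig}
\E\int_0^{t\wedge\tau}\Sigma(|h|)\,ds\le C_\lambda\Big(\delta+\int_0^ty\,ds\Big).
\end{equation}

\emph{Step 2: The weighted norm.} Now take $r=1/4$, $p=|h|$ and $q=\en f$. For $t=0$ and for $t<\tau$ we have $U(q)\le C\lambda$ by Lemma \ref{lem:pot}, and $\|q\|_1=\|f\|_3\le\lambda$. Lemma \ref{lem:key} and \eqref{eq:sig} give
\[
\E\int_0^{t\wedge\tau}R(|h|,\en f)\,ds\le C_\lambda\Big(\delta+\int_0^ty\,ds\Big).
\]
By \eqref{eq:h2}, the same bound holds for $y(t)$. Gronwall's lemma yields $y(T)\le C_{\lambda,T}\,\delta$.
\end{proof}

\appendix
\section{The test function and its potential}\label{app:G}

We fix a smooth, nonnegative, radially nonincreasing mollifier $\eta_\varepsilon$ on $\R^2$ with compact support. Functions supported in a ball of radius less than $1/2$ are also regarded as functions on $\mathbb T^2$.

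\begin{lem}\label{lem:G}
For each $r\in(0,1/4]$ there is an even function $G$ on $\X$ with $0\le G(z)\le C\log_+(r/|z|)$ such that, for small $\varepsilon$ and all $v,v_*$, the function $G^\varepsilon=G*\eta_\varepsilon$ satisfies
\begin{equation}\label{eq:super}
\frac{a(v,v_*)}2\Delta G^\varepsilon+(\bar v-\bar v_*)\cdot\nabla G^\varepsilon\le-\pi\nu\,\Gamma(v-v_*)\,\eta_\varepsilon+Cr^{-2}\jv v\jv{v_*}.
\end{equation}
The constant $C$ does not depend on $r$ or $\varepsilon$.
\end{lem}

\begin{proof}
Let $\kappa=2/\nu$. Let $\chi$ be smooth and nonincreasing, with $\chi=1$ on $[0,1/2]$ and $\chi=0$ on $[1,\infty)$. Define
\[
G(z)=\int_{|z|}^\infty\chi(s/r)\,\frac{\exp(\kappa s)}s\,ds.
\]
Then $0\le G\le\exp(\kappa)\log_+(r/|z|)$. With $s=|z|$, the function $|\nabla G|=\chi(s/r)\exp(\kappa s)/s$ is integrable. In the sense of distributions,
\[
\Delta G=-2\pi\delta_0-\kappa|\nabla G|-\frac{\dot\chi(s/r)\exp(\kappa s)}{rs},
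\]
where $\dot\chi$ is the derivative of $\chi$. The last term is bounded by $Cr^{-2}$. Since $|\nabla G^\varepsilon|\le|\nabla G|*\eta_\varepsilon$, we obtain
\[
\Delta G^\varepsilon+\kappa|\nabla G^\varepsilon|\le-2\pi\eta_\varepsilon+Cr^{-2}.
\]
By (W), $|\bar v-\bar v_*|\le\Gamma(v-v_*)\le\kappa a/2$. So the left hand side of \eqref{eq:super} is at most $\frac a2(-2\pi\eta_\varepsilon+Cr^{-2})$. The two bounds on $a$ in (W) give the claim.
\end{proof}

\begin{lem}\label{lem:pot}
For $f\ge0$ and $r\in(0,1/4]$,
\begin{gather*}
U(f)\le C\Big(1+\|f\|_2+\int\psi_1(f)\Big),\\
U_r(f)\le C\,\frac{1+\cE(f)}{\log(1/r)},\qquad U(\en f)\le C\,(1+\cE(f)).
\end{gather*}
\end{lem}

\begin{proof}
Fix $x$ and put $\ell(y)=\log_+(1/|x-y|)$. We claim that for $k=1,2$
\begin{equation}\label{eq:logk}
\int\ell^kf\,dydv\le C\Big(1+\|f\|_2+\int\psi_k(f)\Big).
\end{equation}
The set where $f\le|x-y|^{-1}\jv v^{-n-1}$ contributes at most a constant, because $\ell^k|x-y|^{-1}$ is integrable in two dimensions. On its complement we have $\ell\le\log(1+f)+(n+1)\log\jv v$, so that $\ell^kf\le C(\psi_k(f)+\en f)$. This proves \eqref{eq:logk}.

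The case $k=1$ gives the first inequality. The other two follow from the case $k=2$, since $\log_+(r/|x-y|)\le\ell^2/\log(1/r)$ and $\ell\,\en\le\ell^2+\jv v^4$.
\end{proof}

\section{Estimates on the collision operator}\label{app:Q}

We begin with a form of the change of variables behind the cancellation lemma of Alexandre, Desvillettes, Villani, Wennberg \cite{ADVW00}.

\begin{lem}\label{lem:change}
For every $v_*$ and every Borel function $\phi\ge0$,
\[
\int B\,\phi(v')\,d\sigma dv\le C\int|v-v_*|^\gamma\,\phi(v)\,dv.
\]
\end{lem}

\begin{proof}
Write $v-v_*=\varrho k$ with $\varrho>0$ and $|k|=1$. Then $v'-v_*=\varrho\zeta$, where $\zeta=\frac{3-\alpha}4k+\frac{1+\alpha}4\sigma$. The length $|\zeta|$ depends only on $k\cdot\sigma$. If $\alpha<1$, it is at least $(1-\alpha)/2$. If $\alpha=1$, it is at least $1/\sqrt2$ wherever $b(k\cdot\sigma)\ne0$, by our convention on $b$. After rescaling $\varrho$, the left hand side equals
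\[
\int_{S^{n-1}\times S^{n-1}}b(k\cdot\sigma)\,|\zeta|^{-n-\gamma}\int_0^\infty\varrho^{n-1+\gamma}\,\phi\Big(v_*+\varrho\frac\zeta{|\zeta|}\Big)\,d\varrho\,dk\,d\sigma.
\]
The image of the finite measure $b\,|\zeta|^{-n-\gamma}\,dk\,d\sigma$ under $(k,\sigma)\mapsto\zeta/|\zeta|$ is rotation invariant. It is therefore a multiple of the surface measure, which proves the claim.
\end{proof}

The next lemma combines an elementary Povzner inequality with a convexity argument in the spirit of Desvillettes, Mouhot \cite{DM05}. Its point is that the production of $\psi_k(f)$ involves one logarithm less than $\psi_k(f)$ itself.

\begin{lem}\label{lem:moments}
Let $0\le g\le f$ be bounded functions of $v$ with compact support. Then
\begin{gather*}
\int\jv v^4Q(g,g)\,dv\le C\,\cR(\en f,\en f),\qquad\int\log(1+f)\,Q(g,g)\,dv\le C\,\cR(f,f),\\
\int\log^2(1+f)\,Q(g,g)\,dv\le C\,\cR(\psi_1(f),f).
\end{gather*}
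\end{lem}

\begin{proof}
The first bound follows from \eqref{eq:weak} and
\[
(\en')^2+(\en'_*)^2-\en^2-\en_*^2\le(\en+\en_*)^2-\en^2-\en_*^2=2\,\en\,\en_*.
\]
For the others, put $L_k(s)=\log^k(1+s)$ and $\Theta_k(s)=\int_0^su\,dL_k(u)$. Then $\Theta_1(s)\le s$ and $\Theta_2(s)\le2\psi_1(s)$. For $s,t\ge0$ we have $s\,(L_k(t)-L_k(s))_+\le\Theta_k(t)$. By the first identity in \eqref{eq:weak} and by Lemma \ref{lem:change},
\[
\int L_k(f)\,Q(g,g)\,dv=\int Bgg_*\big(L_k(f')-L_k(f)\big)\le\int Bf_*\,\Theta_k(f')\le C\,\cR(\Theta_k(f),f).\qedhere
\]
\end{proof}

The following estimate is a one-sided form of the weighted $L^1$ estimate from the homogeneous theory, see \cite{MW99}. As in the weak-strong argument of \cite{L94}, only one of the two functions appears as a coefficient.

\begin{lem}\label{lem:diff}
Let $f,g\ge0$ be functions of $v$ such that $\en\,Q^-(f,f)$ and $\en\,Q^-(g,g)$ are integrable. Let $h=f-g$ and $\phi\in\{1,\en\}$. Then
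\[
\int\phi\,\sgn(h)\big(Q(f,f)-Q(g,g)\big)\,dv\le2\beta\,\cR(|h|,\phi f).
\]
\end{lem}

\begin{proof}
Let $s=\sgn(h)$. By \eqref{eq:weak}, the left hand side is $\frac12\int B\,(ff_*-gg_*)\,J$, where
\[
J=s'\phi'+s'_*\phi'_*-s\phi-s_*\phi_*\qquad\text{and}\qquad|s'\phi'+s'_*\phi'_*|\le\phi+\phi_*.
\]
If $s=s_*=1$, then $ff_*\ge gg_*$ and $J\le0$. If $s=s_*=-1$, then $ff_*\le gg_*$ and $J\ge0$. In both cases the integrand is nonpositive. If $s=1$ and $s_*=-1$, then $-2\phi\le J\le2\phi_*$, $g\le f$ and $ff_*-gg_*=|h|f_*-g|h_*|$. Hence
\[
\tfrac12(ff_*-gg_*)\,J\le|h|\,\phi_*f_*+\phi f\,|h_*|.
\]
The fourth case is symmetric to the third. Integrating against $B$ gives the claim.
\end{proof}

Finally, we estimate the error made by truncating.

\begin{lem}\label{lem:error}
There are numbers $\epsilon_m\to0$, depending only on $T$ and on the parameters in \textup{(B)}, such that every path $f\ge0$ with $\Xi(f)<\infty$ satisfies
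\[
\int_0^T\|Q(f,f)-Q_m(f)\|_2\,dt\le\epsilon_m\,\Xi(f).
\]
\end{lem}

\begin{proof}
Let $g=T_mf$ and $u=f-g$. Since $0\le ff_*-gg_*\le uf_*+fu_*$ and $\en'\le\en+\en_*$, we have
\[
\|Q(f,f)-Q_m(f)\|_2\le C\big(R(u,\en f)+R(\en u,f)\big).
\]
For $2\le K\le m$,
\begin{equation}\label{eq:tail}
u\le f-T_Kf\le f\,1_{f>K}+f\,1_{|v|>K}\le\frac C{\log K}\big(\psi_1(f)+\en f\big).
\end{equation}
We split $R(\en u,f)\le R(\en f,f-T_Kf)+R(\en u,T_Kf)$ and note that $R(\en u,T_Kf)\le C_K\|u\|_3$. As $R$ is symmetric, \eqref{eq:tail} gives
\[
\|Q(f,f)-Q_m(f)\|_2\le\frac C{\log K}\,R\big(\psi_1(f)+\en f,\en f\big)+C_K\|u\|_3.
\]
By \eqref{eq:tail} with $K=m$, we have $\|u\|_0\le C\,\cE(f)/\log m$. H\"older's inequality then yields $\|u\|_3\le\|u\|_0^{1/4}\|f\|_4^{3/4}\le C\,\cE(f)(\log m)^{-1/4}$. So we may take
\[
\epsilon_m=\inf_{2\le K\le m}\Big(\frac C{\log K}+\frac{C_K\,T}{(\log m)^{1/4}}\Big),
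\]
which tends to zero.
\end{proof}

\end{document}
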